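\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}

\begin{document}
\title[A Horrocks construction on $\PP^4$]{The Chern classes of rank two bundles on $\PP^4$ in positive characteristic, after a construction of Horrocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Chern classes of rank $2$ vector bundles on $\PP^4$ in characteristic $2$: Schwarzenberger's congruence is the only restriction. The same holds on $\PP^5$ when $c_1$ is even. In odd characteristic, we show that every pair satisfying the congruence occurs on $\PP^4$ after scaling by a power of Frobenius, with the possible exception of one residue class of discriminants modulo $32$.

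The main tool is an analogue of Horrocks' construction in dimension four. It takes an arbitrary rank $2$ bundle on $\PP^4$ in positive characteristic and produces another, with a prescribed change in the second Chern class.
\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Topological vector bundles of small rank on projective space are plentiful, and algebraic ones are hard to find. The first invariants to compare are the Chern classes. On $\PP^2$, every pair of integers $(c_1,c_2)$ comes from an algebraic bundle of rank $2$ \cite{Sch}. On $\PP^3$ the product $c_1c_2$ must be even, and Horrocks showed that nothing else is required \cite{Hor}. His method is a procedure that builds new bundles from old ones and adds their second Chern classes. Atiyah and Rees used it to algebraize all topological rank $2$ bundles on $\mathbb{CP}^3$ \cite{AR}.

Opie showed that Horrocks' procedure computes a group law on topological bundles, and that such group laws exist in other ranks and dimensions \cite{Op}. Asok, Bachmann and Hopkins showed that every topological bundle on $\mathbb{CP}^n$ becomes algebraic on the Jouanolou device \cite[Theorem 4]{ABH}. Neither result produces algebraic bundles on $\PP^4$ itself.

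On $\PP^4$, the Chern classes of a rank $2$ bundle satisfy Schwarzenberger's condition
\begin{equation}\label{eq:S}
c_2\,(c_2+1-3c_1-2c_1^2)\equiv 0 \pmod{12}. \tag{S}
\end{equation}
This is also the condition for a topological bundle to exist on $\mathbb{CP}^4$ (see \cite[\S7]{AR} and \cite[I.6]{OSS}). In characteristic zero, the known indecomposable examples all derive from the Horrocks--Mumford bundle \cite{HM}. In positive characteristic there are further families, due to Mohan Kumar \cite{Ku} and to Kumar, Peterson and Rao \cite{KPR,KPR2}, and in characteristic $2$ there is Tango's bundle on $\PP^5$ \cite{Ta}; see \cite{RR} for a recent summary. To our knowledge, the set of Chern classes of rank $2$ bundles on $\PP^4$ has not been determined over any field. We determine it in characteristic $2$.

\begin{thm}\label{thm:two}
Let $k$ be a field of characteristic $2$ and let $c_1,c_2\in\Z$.
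\begin{enumerate}
\item[(i)] There is a rank $2$ bundle on $\PP^4_k$ with Chern classes $c_1,c_2$ if and only if \eqref{eq:S} holds.
\item[(ii)] If $c_1$ is even, the same is true on $\PP^5_k$.
\end{enumerate}
In both cases the bundle can be chosen indecomposable.
\end{thm}

Write $\Delta=c_1^2-4c_2$ for the discriminant. Condition \eqref{eq:S} says that $\Delta$ is a square modulo $48$ (Lemma~\ref{lem:S}). So the existence statement in part (i) is the case $p=2$ of the next result, which realizes a positive proportion of all pairs in every positive characteristic.

\begin{thm}\label{thm:exact}
Let $k$ be a field of characteristic $p>0$. If $c_1^2-4c_2$ is a square modulo $4p^2(p^2-1)$, then there is an indecomposable rank $2$ bundle on $\PP^4_k$ with Chern classes $c_1,c_2$.
\end{thm}

For odd $p$, this modulus involves primes that play no role in topology. To remove them we use an operation that, like Horrocks', can be iterated. Recall that pullback by the $q$-power Frobenius replaces $(c_1,c_2)$ by $(qc_1,q^2c_2)$.

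\begin{thm}[A Horrocks construction on $\PP^4$]\label{thm:add}
Let $k$ be algebraically closed of odd characteristic $p$. Let $E$ be any rank $2$ bundle on $\PP^4_k$, and let $n$ be a positive integer. For every sufficiently large power $q$ of $p$ there is a rank $2$ bundle $E'$ on $\PP^4_k$ with
\[
c_1(E')=q\,c_1(E),\qquad c_2(E')=q^2\,\bigl(c_2(E)+24n\bigr).
\]
It is obtained from $E$ by Frobenius pullbacks, twists, and finitely many applications of Construction~\ref{const:main}.
\end{thm}

Applying this to sums of line bundles gives nearly everything that topology allows.

\begin{thm}\label{thm:frob}
Let $k$ be algebraically closed of odd characteristic $p$. Suppose that $(c_1,c_2)$ satisfies \eqref{eq:S} and that $c_1^2-4c_2\not\equiv 20\pmod{32}$. For every sufficiently large power $q$ of $p$ there is an indecomposable rank $2$ bundle on $\PP^4_k$ with Chern classes $qc_1,\ q^2c_2$.
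\end{thm}

\begin{rmk}
For $p\geq5$, condition \eqref{eq:S} is necessary in Theorem~\ref{thm:frob}. The excluded residue class does not arise when $c_1$ is odd, so for such $p$ and $c_1$ the theorem is a complete answer up to Frobenius.
\end{rmk}

\begin{rmk}
We do not settle the algebraizability problem over $\mathbb C$, because our input data are produced using Frobenius. In odd characteristic we cannot remove the factor $q$, and we do not know whether the excluded class is a real exception. In characteristic $2$ we do not treat odd $c_1$ on $\PP^5$.
\end{rmk}

\subsection{Methods}
The syzygies of a codimension $2$ local complete intersection form a vector bundle. If the ideal is a quotient of a rank $3$ bundle, they form a bundle of rank $2$. Given sections $A,B$ of twists of a rank $2$ bundle $E$, and forms $Q,t$, we consider the ideal generated by
\[
QA+tB\qquad\text{and}\qquad t^{m+1}.
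\]
It is a local complete intersection if $Q,t$ are coprime, the sections $A,B,t$ have no common zero, and $A\wedge B\equiv Q^m \pmod{t^m}$. The second requirement consists of five equations, so it is mild on a fourfold. The congruence is a serious constraint, but Frobenius solves it in two ways for every $E$. One solution has $m=p$ and leaves $t$ free, which lets us hit a prescribed discriminant exactly. The other has $m=2$ and changes the discriminant modulo $p^2-1$.

Several ingredients come from earlier work. The use of Frobenius to solve quadratic identities among forms is central to \cite{Ku,KPR,Ta}, and we expect the bundles that we build from split $E$ to be closely related to the ones found there. Varying the grading of a bundle on punctured affine space is an idea of Horrocks \cite{Hor2}. The bundles in Theorem~\ref{thm:two}(ii) are regradings of Tango's bundle, described through the Cayley bundle as in \cite{Fa,Ot}. What we add is a construction that accepts an arbitrary bundle as input, and the determination of the Chern classes that result.

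\subsection{Paper outline}
Section~\ref{sec:setup} collects the facts about discriminants and gradings that we need. Section~\ref{sec:const} gives the construction. In Section~\ref{sec:exact} we prove Theorems~\ref{thm:two} and~\ref{thm:exact}. In Section~\ref{sec:frob} we prove Theorems~\ref{thm:add} and~\ref{thm:frob}, and close with some questions.

\subsection{Conventions}
\begin{itemize}
\item Bundles are algebraic. Chern classes on $\PP^n$ are identified with integers, and $t_0,\dots,t_n$ are the homogeneous coordinates.
\item For a rank $2$ bundle $E$ we put $\Delta(E)=c_1(E)^2-4c_2(E)$. We fix an isomorphism $\det E\cong\OO(c_1(E))$, so that the wedge of two sections of twists of $E$ is a form.
\item For a power $q$ of $p$, we write $E^{(q)}$ and $A^{(q)}$ for the pullbacks of a bundle and a section by the absolute $q$-power Frobenius. Then
\[
\Delta(E^{(q)})=q^2\Delta(E),\qquad A^{(q)}\wedge B^{(q)}=(A\wedge B)^q .
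\]
\end{itemize}

\section{Background and set-up}\label{sec:setup}

This section reduces the existence of bundles with given Chern classes to a question about discriminants. It also records the test that we use for indecomposability.

\subsection{Discriminants}
Twisting by $\OO(j)$ replaces $(c_1,c_2)$ by $(2j+c_1,f(j))$, where
\[
f(T)=T^2+c_1T+c_2 .
\]
Two pairs are related by a twist exactly when they have the same discriminant. It therefore suffices to realize discriminants. The identity $4f(j)=(2j+c_1)^2-\Delta$ shows that, for any $M\geq1$,
\begin{equation}\label{eq:root}
f \text{ has a root modulo } M\iff \Delta\text{ is a square modulo }4M .
\end{equation}
For the implication from right to left, note that a square root of $\Delta$ modulo $4$ has the parity of $c_1$.

\begin{lem}\label{lem:S}
The Chern classes of a rank $2$ bundle on $\PP^n_k$ with $n\geq4$ satisfy \eqref{eq:S}. A pair $(c_1,c_2)$ satisfies \eqref{eq:S} if and only if $\Delta$ is a square modulo $48$.
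\end{lem}

\begin{proof}
Let $\lambda,\mu\in\mathbb C$ satisfy $\lambda+\mu=c_1$ and $\lambda\mu=c_2$. The group $K_0(\PP^n)$ is generated by line bundles, so there are integers $n_j$ with $\lambda^i+\mu^i=\sum_j n_jj^i$ for $0\le i\leq4$. Hence $\binom{\lambda}{4}+\binom{\mu}{4}$ is an integer. Since
\[
\binom{\lambda}{4}+\binom{\mu}{4}-\binom{c_1}{4}=\frac{c_2\,(c_2-11+9c_1-2c_1^2)}{12},
\]
we obtain \eqref{eq:S}.

By \eqref{eq:root}, it remains to show that \eqref{eq:S} holds exactly when $f$ has a root modulo $12$. If there is a root, then $(c_1,c_2)$ is congruent modulo $12$ to the Chern classes of a split bundle, so \eqref{eq:S} holds.

Conversely, assume \eqref{eq:S}. Modulo $3$, either $c_2\equiv0$, or $c_2\equiv-1-c_1^2$ and $\Delta\equiv1-c_1^2$ is a square. In both cases $f$ has a root modulo $3$. Modulo $4$ there are two cases.
\begin{itemize}
\item If $c_1$ is even, \eqref{eq:S} reads $f(0)f(1)\equiv0$. The two factors have opposite parity, so one is divisible by $4$.
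\item If $c_1$ is odd, \eqref{eq:S} forces $c_2$ to be even. Then one of $f(0)=c_2$ and $f(2)\equiv c_2+2$ is divisible by $4$.\qedhere
\end{itemize}
\end{proof}

\subsection{Changing the grading}
For positive integers $\mathbf w=(w_0,\dots,w_n)$, let $\pi_{\mathbf w}$ be the self-map $(t_i)\mapsto(t_i^{w_i})$ of $\A^{n+1}\smallsetminus0$. The following observation underlies the method of \cite{Hor2}.

\begin{lem}\label{lem:grading}
Let $n\geq1$ and let $\mathcal F$ be a vector bundle on $\A^{n+1}\smallsetminus0$. Let $E$ and $E'$ be bundles on $\PP^n$ whose pullbacks to $\A^{n+1}\smallsetminus0$ are $\pi_{\mathbf w}^*\mathcal F$ and $\pi_{\mathbf w'}^*\mathcal F$. Then $E$ is a sum of line bundles if and only if $E'$ is.
\end{lem}

\begin{proof}
Let $N=\Gamma(\mathcal F)$, a finitely generated module over the polynomial ring. The substitution $t_i\mapsto t_i^{w_i}$ is faithfully flat, and the base change of $N$ along it is $\bigoplus_jH^0(E(j))$. This graded module is projective exactly when $E$ is a sum of line bundles. So $E$ splits if and only if $N$ is projective, and likewise for $E'$.
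\end{proof}

A split rank $2$ bundle has a perfect square as its discriminant. So one grading with negative discriminant shows that every grading gives an indecomposable bundle.

\section{The construction}\label{sec:const}

In this section $k$ is any field, and $E$ is a rank $2$ bundle on $\PP^n_k$ with $n\geq2$. We describe the input to the construction, and then compute its output.

\begin{defn}\label{defn:datum}
Let $m,d,e$ be positive integers with $(m+1)d+e\equiv c_1(E)\pmod2$, and put
\begin{equation}\label{eq:ab}
\alpha=\frac{(m-1)d+e-c_1(E)}{2},\qquad \beta=\frac{(m+1)d-e-c_1(E)}{2}.
\end{equation}
An \emph{$(m,d,e)$-datum} on $E$ consists of sections $A\in H^0(E(\alpha))$ and $B\in H^0(E(\beta))$, and forms $Q$ and $t$ of degrees $d$ and $e$, such that:
\begin{enumerate}
\item[(D1)] $Q$ and $t$ have no common factor;
\item[(D2)] $A$, $B$ and $t$ have no common zero; and
\item[(D3)] $t^m$ divides $A\wedge B-Q^m$.
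\end{enumerate}
\end{defn}

The integers in \eqref{eq:ab} are chosen so that $A\wedge B$ has degree $md$ and $\alpha+d=\beta+e$.

\begin{const}\label{const:main}
Given such a datum, put $G=E(\alpha+d)$ and $w=QA+tB\in H^0(G)$. We define $E'$ and the ideal sheaf $J$ to be the kernel and the image of
\[
(w,\ t^{m+1})\colon\ G^*\oplus\OO(-(m+1)e)\longrightarrow\OO .
\]
\end{const}

\begin{prop}\label{prop:main}
The sheaf $E'$ is a vector bundle of rank $2$, and
\[
\Delta(E')=\Delta(E)-(m^2-1)\,e\,(2d-e).
\]
\end{prop}

\begin{proof}
We first describe $J$ locally. Let $z$ be a point of its zero scheme $Z$. Then $t(z)=0$ and $Q(z)A(z)=0$. If $A(z)=0$, then (D3) gives $Q(z)=0$. So $Q(z)=0$ in all cases, and $Z$ has the same support as the complete intersection $\{Q=t=0\}$.

Work in the local ring at $z$, trivialize $\OO(1)$, and write $A\wedge B=Q^m+t^mu$.

Suppose that $A(z)\neq0$. Complete $A$ to a basis $A,C$ with $A\wedge C=1$. Then $B=bA+(A\wedge B)C$ for some $b$, and
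\[
w=(Q+bt)\,A+t\,(Q^m+t^mu)\,C .
\]
Modulo $Q+bt$, the second coefficient is a multiple of $t^{m+1}$. Hence
\begin{equation}\label{eq:loc1}
J_z=(Q+bt,\ t^{m+1}).
\end{equation}

Suppose that $A(z)=0$. Then $B(z)\neq0$ by (D2). Choose a basis $B,C$ with $C\wedge B=1$. Then $A=aB+(A\wedge B)C$ with $a(z)=0$, and
\[
w=(t+aQ)\,B+Q\,(Q^m+t^mu)\,C .
\]
Modulo $t+aQ$, the second coefficient is $Q^{m+1}$ times the unit $1+(-a)^mu$, and $t^{m+1}$ is a multiple of $Q^{m+1}$. Hence
\begin{equation}\label{eq:loc2}
J_z=(t+aQ,\ Q^{m+1}).
\end{equation}

By (D1), $Z$ has codimension $2$. It is therefore a local complete intersection, and $J$ has projective dimension at most $1$ everywhere. It follows that $E'$ is locally free of rank $2$.

Put $N=m+1$. For a system of parameters $f,g$ in a regular local ring of dimension $2$, the colength of $(f,g^N)$ is $N$ times the colength of $(f,g)$. We have $(Q+bt,t)=(Q,t)$ and $(t+aQ,Q)=(Q,t)$. So \eqref{eq:loc1} and \eqref{eq:loc2} give $\deg Z=Nde$. Thus $c_1(J)=0$ and $c_2(J)=Nde$, and the Whitney formula yields
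\[
c_1(E')=-c_1(G)-Ne,\qquad c_2(E')=c_2(G)+Ne\,c_1(G)-Nde .
\]
Since $c_1(G)=Nd+e$ and $\Delta(G)=\Delta(E)$, we find
\begin{align*}
\Delta(E')&=\Delta(E)-2Ne(Nd+e)+N^2e^2+4Nde\\
&=\Delta(E)-N(N-2)\,e\,(2d-e).\qedhere
\end{align*}
\end{proof}

\section{Bundles with prescribed Chern classes}\label{sec:exact}

Here we prove the results that need no Frobenius factor. On both $\PP^4$ and $\PP^5$ we exhibit a family of bundles with discriminants of the form $\gamma^2-MXY$, where $M$ is a constant. We then set $X=1$ and solve for $Y$. Taking $\gamma$ very negative keeps all the degrees positive.

\subsection{Proof of Theorems~\ref{thm:exact} and~\ref{thm:two}(i)}
Let $k$ have characteristic $p$. Fix positive integers $X,Y,d$ with $d\geq X+Y$, and put
\[
E_0=\OO(X)\oplus\OO(Y),\qquad e=d+p\,(d-X-Y).
\]
Consider the sections
\[
A_0=(t_2^{\,d-Y},\ t_3^{\,d-X})\in H^0\bigl(E_0(d-X-Y)\bigr),\qquad B_0=(t_0^{X},\ t_1^{Y})\in H^0(E_0).
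\]
We claim that
\[
A=A_0^{(p)},\qquad B=B_0^{(p)},\qquad Q=A_0\wedge B_0,\qquad t=t_4^{\,e}
\]
is a $(p,d,e)$-datum on $E_0^{(p)}$. Formula \eqref{eq:ab} gives $\alpha=p(d-X-Y)$ and $\beta=0$, as required. The form $Q$ is nonzero and does not involve $t_4$, which gives (D1). Condition (D2) is clear, and (D3) holds because $A\wedge B=Q^p$.

Let $E(X,Y,d)$ be the resulting bundle on $\PP^4$. Since $e(2d-e)=d^2-(e-d)^2$, Proposition~\ref{prop:main} gives
\begin{align}
\Delta\bigl(E(X,Y,d)\bigr)&=p^2(X-Y)^2-(p^2-1)\bigl(d^2-p^2(d-X-Y)^2\bigr)\notag\\
&=\bigl(p^2(X+Y)-(p^2-1)d\bigr)^2-4p^2XY.\label{eq:disc}
\end{align}

\begin{lem}\label{lem:indec}
Every bundle $E(X,Y,d)$ is indecomposable.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the sheaf on $\A^5\smallsetminus0$ of syzygies of the three polynomials
\[
(t_1t_2-t_0t_3)\,t_2^p+t_4t_0^p,\qquad (t_1t_2-t_0t_3)\,t_3^p+t_4t_1^p,\qquad t_4^{p+1}.
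\]
The pullback of $E(X,Y,d)$ to $\A^5\smallsetminus0$ is $\pi_{\mathbf w}^*\mathcal F$ for $\mathbf w=(X,Y,d-Y,d-X,e)$. In particular $\mathcal F$ is locally free, as $\pi_{\mathbf w}$ is faithfully flat. By \eqref{eq:disc}, $E(1,1,2)$ has discriminant $-4(p^2-1)<0$. Now apply Lemma~\ref{lem:grading}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
By \eqref{eq:root}, $f$ has a root modulo $p^2$ and a root modulo $p^2-1$. By the Chinese remainder theorem there is an integer $j$ with
\[
f(j)\equiv0\pmod{p^2},\qquad f(j-1)\equiv0\pmod{p^2-1}.
\]
Take $j$ so negative that $\gamma=2j+c_1$ is negative and $f(j)$ is positive. Put $X=1$ and $Y=f(j)/p^2$. Then
\[
0\equiv f(j-1)=f(j)-\gamma+1\equiv X+Y-\gamma\pmod{p^2-1}.
\]
So $d=X+Y+(X+Y-\gamma)/(p^2-1)$ is an integer larger than $X+Y$. It satisfies $p^2(X+Y)-(p^2-1)d=\gamma$. By \eqref{eq:disc}, the discriminant of $E(X,Y,d)$ is
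\[
\gamma^2-4f(j)=c_1^2-4c_2 .
\]
A twist of this bundle has Chern classes $c_1,c_2$, and it is indecomposable by Lemma~\ref{lem:indec}.
\end{proof}

For $p=2$ we have $4p^2(p^2-1)=48$. So Theorem~\ref{thm:two}(i) follows from Theorem~\ref{thm:exact} and Lemma~\ref{lem:S}.

\begin{example}
Take $p=2$, $X=Y=1$ and $d=4$, so that $Q=t_1t_2^3+t_0t_3^3$ and $t=t_4^8$. The syzygies of
\[
Qt_2^6+t_0^2t_4^8,\qquad Qt_3^6+t_1^2t_4^8,\qquad t_4^{24}
\]
form a bundle on $\PP^4$ with $c_1=-44$ and $c_2=484$. Its twist by $\OO(22)$ is indecomposable and has $c_1=c_2=0$.
\end{example}

\subsection{Proof of Theorem~\ref{thm:two}(ii)}
Let $k$ have characteristic $2$. Condition \eqref{eq:S} is necessary by Lemma~\ref{lem:S}, so we prove existence.

We use the following standard facts about the split group of type $G_2$, which hold in every characteristic (see \cite{SV} for the group, and \cite{Ot,Fa} for the bundle). The group acts on the seven-dimensional space of trace zero octonions. A maximal torus $T$ has weights $0,\pm\epsilon_1,\pm\epsilon_2,\pm\epsilon_3$ there, with $\epsilon_1+\epsilon_2+\epsilon_3=0$. In suitable weight coordinates, the invariant quadric $\mathcal Q\subset\PP^6$ is
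\[
u^2=x_1y_1+x_2y_2+x_3y_3 .
\]
It is the homogeneous space $G_2/P$, where $P$ is the stabilizer of the line of weight $\epsilon_1$. The Levi factor of $P$ is $GL_2$, with roots $\pm(\epsilon_2-\epsilon_3)$. The standard representation of this factor defines a homogeneous rank $2$ bundle $\mathcal C$ on $\mathcal Q$, the Cayley bundle.

Let $h$ be the $T$-equivariant hyperplane class. At a fixed point where $h$ restricts to $\pm\epsilon_1$, the equivariant discriminant of $\mathcal C$ restricts to
\[
(\epsilon_2-\epsilon_3)^2=2(\epsilon_1^2+\epsilon_2^2+\epsilon_3^2)-3\epsilon_1^2 .
\]
The other fixed points are symmetric. Equivariant Chow classes on $G_2/P$ are determined by their restrictions to the fixed points, so
\begin{equation}\label{eq:cayley}
\Delta^T(\mathcal C)=2(\epsilon_1^2+\epsilon_2^2+\epsilon_3^2)-3h^2 .
\end{equation}

Let $d,e_1,e_2,e_3$ be integers with $e_1+e_2+e_3=0$ and $d>|e_i|$ for all $i$. Let $\xi_i$ and $\eta_i$ be powers of the six coordinates of $\PP^5$, of degrees $d+e_i$ and $d-e_i$. In characteristic $2$, Tango's substitution
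\[
x_i=\xi_i^2,\qquad y_i=\eta_i^2,\qquad u=\xi_1\eta_1+\xi_2\eta_2+\xi_3\eta_3
\]
defines a morphism $\A^6\smallsetminus0\to\mathcal Q$. It is equivariant for $\mathbb G_m$, acting on $\mathcal Q$ through the cocharacter of $T$ that pairs with $\epsilon_i$ to give $2e_i$. The pullback of $\mathcal C$ therefore descends to a bundle $V$ on $\PP^5$. The class $h$ pulls back to $2d$, so \eqref{eq:cayley} gives
\[
\tfrac14\Delta(V)=2(e_1^2+e_2^2+e_3^2)-3d^2 .
\]
For $d=1$ and $e_i=0$ this is negative. By Lemma~\ref{lem:grading}, all the bundles $V$ are indecomposable.

Now substitute $e_1=X-d$, $e_2=d-Y$ and $e_3=Y-X$, where $X,Y>0$ and $d>X+Y$. The inequalities $d>|e_i|$ hold, and
\[
\tfrac14\Delta(V)=\bigl(2(X+Y)-d\bigr)^2-12XY .
\]
Suppose that $c_1$ is even and \eqref{eq:S} holds. After a twist we may assume $c_1=0$. By Lemma~\ref{lem:S} and \eqref{eq:root}, there is a negative integer $\gamma$ such that $\gamma^2+c_2$ is a positive multiple of $12$. Put
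\[
X=1,\qquad Y=(\gamma^2+c_2)/12,\qquad d=2(X+Y)-\gamma .
\]
Then $\Delta(V)=-4c_2$, so a twist of $V$ has the required Chern classes.\qed

\section{Iterating the construction}\label{sec:frob}

Throughout this section $k$ is algebraically closed of odd characteristic $p$. We first show that every bundle on $\PP^4$ carries two kinds of data after a Frobenius pullback. We then combine them to prove Theorems~\ref{thm:add} and~\ref{thm:frob}.

Put $R=\Z[1/p]$, and let
\[
\D=\{\,\Delta(E)/q^2 \ :\ E\text{ a rank $2$ bundle on }\PP^4_k,\ q\text{ a power of }p\,\}\subset R .
\]
Since $R/2R=\Z/2$, elements of $R$ have a parity. The parity of $\Delta(E)/q^2$ is that of $c_1(E)$.

\subsection{Two ways to solve the congruence}

\begin{prop}\label{prop:moves}
For every $\delta\in\D$ there is a real number $d_0$ with the following properties. Let $d,e\in R$ satisfy $d\geq d_0$ and $0<e\leq d$.
\begin{enumerate}
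\item[(a)] If $e\equiv\delta\pmod2$, then $\delta-(p^2-1)\,e\,(2d-e)\in\D$.
\item[(b)] If $d\equiv\delta\pmod 2$ and $e\in2dR$, then $\delta-3\,e\,(2d-e)\in\D$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\delta=\Delta(E)/q_0^2$. After a twist we may assume that $E$ is globally generated. Put $d_0=c_1(E)/q_0$.

Replacing $(E,q_0)$ by $(E^{(q)},qq_0)$ preserves $\delta$, $d_0$ and global generation. So, given $d$ and $e$, we may assume that $\tilde d=q_0d$ and $\tilde e=q_0e$ are integers.

Let $m=p$ in case (a) and $m=2$ in case (b). The parity hypotheses give $(m+1)\tilde d+\tilde e\equiv c_1(E)\pmod2$. Define $\alpha$ and $\beta$ by \eqref{eq:ab}, using $(m,\tilde d,\tilde e)$. They are non-negative, because $\tilde d\geq c_1(E)$ and $\tilde e\leq\tilde d$. Hence $E(\alpha)\oplus E(\beta)$ is a globally generated bundle of rank $4$ on $\PP^4$.

Choose a general section $(A_0,B_0)$ of this bundle. Its zero set $\Sigma$ is finite, by a dimension count on the incidence variety. Also $A_0\wedge B_0$ is a nonzero form of degree $m\tilde d$.

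In case (a), let $t$ be a general form of degree $p\tilde e$. It is coprime to $A_0\wedge B_0$ and has no zero on $\Sigma$. Then
\[
A=A_0^{(p)},\qquad B=B_0^{(p)},\qquad Q=A_0\wedge B_0,\qquad t
\]
is a $(p,p\tilde d,p\tilde e)$-datum on $E^{(p)}$, since $A\wedge B=Q^p$. By Proposition~\ref{prop:main}, the resulting bundle has discriminant
\[
(pq_0)^2\bigl(\delta-(p^2-1)e(2d-e)\bigr).
\]

In case (b), write $e=2\theta d$ with $\theta\in R$, so that $0<\theta\leq\frac12$. Choose a power $q$ of $p$ for which $j=q\theta$ is an integer. Let $Q_0$ be a general form of degree $\tilde d$. It is coprime to $A_0\wedge B_0$ and has no zero on $\Sigma$. Put $P=A_0\wedge B_0-Q_0^2$, and take
\[
A=A_0^{(q)},\qquad B=B_0^{(q)},\qquad Q=Q_0^{\,q},\qquad t=P^{\,j}.
\]
The degree of $t$ is $2j\tilde d=q\tilde e$. We check the three conditions.
\begin{itemize}
\item The forms $P$ and $Q_0$ are coprime, which gives (D1).
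\item On $\Sigma$ we have $P=-Q_0^2\neq0$, which gives (D2).
\item We have $A\wedge B-Q^2=P^q$ and $2j\leq q$, which gives (D3).
\end{itemize}
So this is a $(2,q\tilde d,q\tilde e)$-datum on $E^{(q)}$. The resulting bundle has discriminant $(qq_0)^2\bigl(\delta-3e(2d-e)\bigr)$.
\end{proof}

The threshold $d_0$ depends on the bundle, and we have no control over how it grows under iteration. This causes no difficulty, because we can compensate for a large $d$ by taking $e$ small. The first kind of datum then gives exact changes of discriminant.

\begin{cor}\label{cor:exactmove}
If $\delta\in\D$ and $r\in R$ is positive, then $\delta-4(p^2-1)r\in\D$.
\end{cor}

\begin{proof}
Suppose that $\delta$ is even. Apply Proposition~\ref{prop:moves}(a) with $e=2p^{-i}$ and $d=p^{-i}+rp^i$ for large $i$. Then $e(2d-e)=4r$.

Suppose that $\delta$ is odd, and let $r'\in R$ be positive and odd. Taking $e=p^{-i}$ and $d=(p^{-i}+r'p^i)/2$ for large $i$ shows that $\delta-(p^2-1)r'\in\D$. This element is again odd. Now write $4r$ as a sum of two positive odd elements of $R$, one of them a small power of $p$, and apply this step twice.
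\end{proof}

The second kind of datum changes the residue modulo $4(p^2-1)$, while moving the discriminant by as little as we like.

\begin{cor}\label{cor:smallmove}
Let $\delta\in\D$ and $\varepsilon>0$. Put $c=2$ if $\delta$ is even and $c=1$ if $\delta$ is odd. There is $\delta'\in\D$ with
\[
\delta-\varepsilon<\delta'<\delta,\qquad \delta'\equiv\delta+24c^2\pmod{4(p^2-1)R}.
\]
\end{cor}

\begin{proof}
Choose $i$ such that $d=cp^{2i}$ is at least $d_0$. Put $\theta=2p^{-2l}$ with $l\geq1$, and $e=2\theta d$. By Proposition~\ref{prop:moves}(b), we have $\delta'=\delta-\eta\in\D$, where
\[
\eta=12\,\theta(1-\theta)\,d^2=24c^2\,p^{4i-2l}\,(1-2p^{-2l}).
\]
This is positive, and it is less than $\varepsilon$ for large $l$. Every even power of $p$ is congruent to $1$ modulo $(p^2-1)R$. Hence $\eta\equiv-24c^2$ modulo $24(p^2-1)R$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:add} and~\ref{thm:frob}}

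\begin{proof}[Proof of Theorem~\ref{thm:add}]
Put $\delta=\Delta(E)$ and $\delta^*=\delta-96n$. Let $c$ be as in Corollary~\ref{cor:smallmove}. Since $24c^2$ divides $96$, there is an integer $s\geq1$ with
\[
24c^2s\equiv-96n\pmod{4(p^2-1)}.
\]
Apply Corollary~\ref{cor:smallmove} $s$ times with $\varepsilon=1/s$. The parity, and hence $c$, is the same at each step. We obtain $\delta_1\in\D$ with
\[
\delta_1>\delta-1>\delta^*,\qquad \delta_1\equiv\delta^*\pmod{4(p^2-1)R}.
\]
Corollary~\ref{cor:exactmove} now gives $\delta^*\in\D$.

So there are a power $q_1$ of $p$ and a bundle of discriminant $q_1^2\delta^*$. By the proof of Proposition~\ref{prop:moves}, this bundle is built from $E$ by the stated operations. Its Frobenius pullbacks have discriminant $q^2\delta^*$ for all powers $q\geq q_1$. This is the discriminant of the pair $\bigl(qc_1(E),\,q^2(c_2(E)+24n)\bigr)$, so a twist has these Chern classes.
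\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frob}]
By Lemma~\ref{lem:S}, $\Delta=c_1^2-4c_2$ is a square modulo $3$ and modulo $16$. The residues modulo $32$ that are squares modulo $16$ are
\[
0,\ 1,\ 4,\ 9,\ 16,\ 17,\ 20,\ 25,
\]
and all of them except $20$ are squares modulo $32$. So $\Delta$ is a square modulo $96$. Choose an integer $\gamma$ such that $\gamma^2=\Delta+96n$ with $n>0$.

Apply Theorem~\ref{thm:add} to $\OO\oplus\OO(\gamma)$. For all large $q$ we obtain a bundle of discriminant $q^2\Delta$, and a twist of it has Chern classes $qc_1,\ q^2c_2$. If $\Delta$ is not a perfect square, this bundle is indecomposable. If $\Delta$ is a perfect square, Theorem~\ref{thm:exact} supplies an indecomposable bundle with the same Chern classes.
\end{proof}

We end with the questions that these results leave open.

\begin{prob}
\begin{enumerate}
\item In odd characteristic, is there a rank $2$ bundle on $\PP^4$ with $c_1=0$ and $c_2=3q^2$ for some power $q$ of $p$? This is the simplest case excluded from Theorem~\ref{thm:frob}.
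\item In characteristic $2$, which pairs with $c_1$ odd occur on $\PP^5$?
\item Must the discriminant of an unstable rank $2$ bundle on $\PP^4$ in characteristic $p$ be a square modulo $p$? This holds for all the bundles constructed above.
\end{enumerate}
\end{prob}

A positive answer to (3) would have consequences over $\mathbb C$. A complex algebraic bundle with $\Delta>0$ is unstable by Bogomolov's inequality, and it specializes to an unstable bundle in almost every characteristic. Its discriminant would then be a square modulo almost every prime, and so a perfect square. The topological bundle on $\mathbb{CP}^4$ with $c_1=1$ and $c_2=-8$, which has $\Delta=33$, would then have no algebraic structure.

\end{document}
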